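\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{question}{Question}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{The chromatic number of an infinitesimal plane layer is seven}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the chromatic number of a thin Euclidean layer with forbidden distance $1$.

We show that $\chi(\R^2\times[0,\eps])\ge 7$ for every $\eps>0$, with no assumption on the color classes. Hence $\chi(\R^2\times[0,\eps]^k)=7$ for all $k\ge1$ and $0<\eps<\sqrt{3/(7k)}$. The best previous lower bound valid for all $\eps>0$ was $6$, for every $k$.
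\end{abstract}

\medskip
{\bf Keywords:} chromatic number of the plane, chromatic numbers of layers, measurable colorings.

\section{Introduction}

A coloring of a set $X\subset\R^n$ is \emph{proper} if points at distance $1$ have different colors, and $\chi(X)$ is the least number of colors in a proper coloring. The Nelson--Hadwiger problem asks for $\chi(\R^2)$. Its present state is as follows.

\begin{theorem}[\cite{OAI}]\label{plane}
$6\le\chi(\R^2)\le7$.
\end{theorem}

Kanel-Belov, Voronov and Cherkashin~\cite{KVC} proposed to thicken the plane slightly and to color the \emph{layer} $\R^2\times[0,\eps]^k$. Seven colors still suffice when $\eps$ is small. They proved that five colors are necessary for $k=1$ and six for $k=2$, and they left the following problem open.

\begin{question}\label{q1}
Is there a $k$ such that $\chi(\R^2\times[0,\eps]^k)=7$ for all sufficiently small $\eps>0$?
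\end{question}

We show that the answer is positive, already for $k=1$. If the region between two parallel planes is colored arbitrarily in six colors, then it contains two points of the same color at distance exactly $1$, however close the planes are (Theorem~\ref{main}). So the chromatic numbers of all sufficiently thin two-dimensional layers are now known.

\section{On chromatic numbers of spaces}

\subsection{The plane}

The upper bound $7$ comes from the classical hexagonal coloring. Falconer~\cite{F} showed that a measurable coloring needs five colors, and de~Grey~\cite{dG} removed the measurability assumption in 2018. The lower bound $6$ was obtained in a 2026 preprint of OpenAI~\cite{OAI}.

More is known under stronger restrictions. If all distances in $[1-\delta,1+\delta]$ are forbidden, then six colors are needed by Currie and Eggleton~\cite{CE}, and seven by Voronov~\cite{V}, as Exoo had conjectured. Sokolov and Voronov~\cite{SV} proved that polygonal colorings also need seven colors.

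\subsection{Layers}

The original bounds are these.

\begin{theorem}[\cite{KVC}]\label{old}
For every $\eps>0$ one has $\chi(\R^2\times[0,\eps])\ge5$ and $\chi(\R^2\times[0,\eps]^2)\ge6$. If $k\eps^2<3/7$, then $\chi(\R^2\times[0,\eps]^k)\le7$.
\end{theorem}

Both lower bounds now follow from Theorem~\ref{plane}, which leaves the values $6$ and $7$ for each $k$. For three-dimensional layers, the bound $\chi(\R^3\times[0,\eps]^6)\ge10$ is proved in~\cite{CKSV}.

\subsection{Arbitrary and measurable colorings}

The proof of Theorem~\ref{plane} reduces arbitrary colorings of $\R^2$ to measurable ones. Such a reduction was obtained for $\R^n$, $n\ge4$, by Davies~\cite{D}, and for $\R^3$ by Koshelev, Kupavskii and Voronov~\cite{KKV}, who deduced that $\chi(\R^3)\ge7$.

In dimensions two and three the reduction rests on the following theorem, which we also use. Let $E\subset\mathbb C=\R^2$ be the additive group of all algebraic numbers with the discrete topology, and let $\widehat E$ be its compact dual group. The group $E_1=\{u\in E:|u|=1\}$ acts on $E$ by multiplication, and hence on $\widehat E$. Let $\mathcal C\subset\widehat E$ be the Borel set of the characters $z\mapsto e^{i\xi\cdot z}$, $\xi\in\R^2$.

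\begin{theorem}[{\cite[Theorem 2.3]{OAI}}]\label{rigid}
An $E_1$-invariant Borel probability measure $\nu$ on $\widehat E$ with $\nu(\mathcal C)=0$ is the Haar measure.
\end{theorem}

\section{Main results}

\subsection{Chromatic numbers of two-dimensional layers}

\begin{theorem}\label{main}
For every $\eps>0$,
$$\chi(\R^2\times[0,\eps])\ge7.$$
Consequently, $\chi(\R^2\times[0,\eps]^k)=7$ whenever $k\ge1$ and $0<\eps<\sqrt{3/(7k)}$.
\end{theorem}

This contains the bound $\chi(\R^3)\ge7$. It also contains the Euclidean case of the theorem of~\cite{V}, since a coloring of the plane with a forbidden interval lifts to a proper coloring of a thin layer.

\subsection{Measurable colorings of a layer}

From now on $0<\eps<1$ and $\Sigma=\R^2\times(0,\eps)$.

\begin{definition}
A \emph{measurable $m$-coloring} of $\Sigma$ is a family of disjoint Borel sets $A_1,\dots,A_m\subset\Sigma$ which cover almost all of $\Sigma$, and none of which contains two points at distance $1$.
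\end{definition}

Theorem~\ref{main} splits into two statements.

\begin{theorem}\label{meas}
The layer $\Sigma$ has no measurable $6$-coloring.
\end{theorem}

\begin{theorem}\label{transfer}
If $\Sigma$ has a proper $m$-coloring, then it has a measurable $m$-coloring.
\end{theorem}

Most of the work goes into Theorem~\ref{meas}, whose proof uses only classical analysis and topology. Theorem~\ref{rigid} enters only in the proof of Theorem~\ref{transfer}.

\subsection{Triple points}

Suppose that $A_1,\dots,A_6$ is a measurable coloring of $\Sigma$. Let $V_i$ be the support of the Lebesgue measure restricted to $A_i$. These closed sets cover $\Sigma$. By a \emph{continuum} we mean a compact connected set with more than one point. For a continuum $C$ consider the open set
$$U(C)=\Big\{y\in\R^3:\ \min_{z\in C}|y-z|<1<\max_{z\in C}|y-z|\Big\}.$$

\begin{definition}
A continuum $C\subset\Sigma$ \emph{has color $i$} if $C\subset V_i$ and $U(C)\cap V_i=\emptyset$. For a set $T$ of three colors, a \emph{triple point of type $T$} is a point of a continuum that has all the colors in $T$.
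\end{definition}

Theorem~\ref{meas} is deduced from three lemmas.

\begin{lemma}\label{L1}
Triple points of disjoint types are at distance at least $2$.
\end{lemma}

\begin{lemma}\label{L2}
The distance between two triple points of the same type in one horizontal plane does not belong to $[1,2)$.
\end{lemma}

\begin{lemma}\label{L3}
Let $x$ be a triple point of type $T$, and let $T'$ be a triple of colors with $|T\cap T'|=1$. Then for every $\delta>0$ there is a triple point of type $T'$ within distance $1+\delta$ of $x$.
\end{lemma}

This scheme comes from Voronov's work~\cite{V} on a forbidden interval, where one may assume that the coloring is polygonal. In particular, Lemma~\ref{L2} is a version of his ``bicycle'' theorem, and Lemma~\ref{L3} uses his idea of following three boundary curves into a disc. The sets $U(C)$ appear for planar maps in~\cite{SV}. Palettes, smoothing outside balls of small total radius, and limiting continua are adapted from~\cite{OAI}, where they serve for boundaries between two colors in the plane.

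The main new ingredient is Proposition~\ref{acyclic}. It implies that, after smoothing, the curves along which three given colors meet have no ends modulo $2$, however irregular the coloring is. Small closed curves then cancel in parity counts, and the other curves converge to continua of three colors.

\section{Proofs}

Up to the end of Section~\ref{secmeas} we fix a measurable $6$-coloring of $\Sigma$. Sets of colors are written as words, so that $12=\{1,2\}$. We put $W_T=\Sigma\setminus\bigcup_{i\in T}V_i$ and $W=W_{456}$. The unit sphere centered at $x$ is $S(x)$, its uniform probability measure is $\sigma_x$, and $\sigma=\sigma_0$. We shall use the fact that
\begin{equation}\label{three}
\text{three distinct unit spheres in $\R^3$ have at most two common points.}
\end{equation}

\begin{prop}\label{cont}
(a) If continua $C$ and $C'$ have a common color, then the distances between points of $C$ and points of $C'$ are either all at most $1$ or all at least $1$. In particular, $\diam C\le1$.

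(b) Let $x$ be a triple point of type $T$. There are spheres of radius less than $1$, arbitrarily close to $S(x)$, whose intersection with $\Sigma$ lies in $W_T$ apart from at most two points.
\end{prop}

\begin{proof}
(a) Suppose that $|z_0-y_0|>1>|z_1-y_1|$, where $z_j\in C$ and $y_j\in C'$. Take $z\in C$ near $z_0$ and $y\in C'$ near $y_1$. Since $z\notin U(C')$, we have $|z-y|\ge1$. Since $y\notin U(C)$, we have $|z-y|\le1$. There are infinitely many choices of both $z$ and $y$, which contradicts~\eqref{three}. For the last assertion take $C'=C$.

(b) Let $C\ni x$ have all colors in $T$, and take distinct $z_1,z_2,z_3\in C$ near $x$. The equation $\sum_j|y-z_j|^2=3$ defines a sphere of radius less than $1$ close to $S(x)$. A point of this sphere either lies in $U(C)$ or is at distance $1$ from each $z_j$. Now apply~\eqref{three}.
\end{proof}

\subsection{Proof of Lemma~\ref{L1}}

Suppose that $x,x'$ have disjoint types $T,T'$ and $|x-x'|<2$. Moving $x$ along its continuum, we may assume that $x\ne x'$. The spheres given by Proposition~\ref{cont}(b) then meet in a circle whose center is close to $(x+x')/2$ and so lies in $\Sigma$. Such a circle has an arc in $\Sigma$. All but finitely many points of this arc lie in $W_T\cap W_{T'}$, which is empty. \qed

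\subsection{The local complex of a point}

Put $g_i=\sigma*\one_{A_i}$ and $g_I=\sum_{i\in I}g_i$. The function $g_i$ is defined everywhere and vanishes on $A_i$. Since $\widehat\sigma(\xi)=O(|\xi|^{-1})$, it belongs to the Sobolev space $H^1_{\rm loc}(\R^3)$.

The measure $\sigma*\sigma$ has density $\Phi(w)=1/(8\pi|w|)$ on the ball $|w|<2$. Hence
\begin{equation}\label{shift}
\int|g_i(x'+e)-g_i(x+e)|\,d\sigma(e)\le\int|\one_{A_i}(x'+w)-\one_{A_i}(x+w)|\,\Phi(w)\,dw\to0\qquad(x'\to x).
\end{equation}
Thus the mollifications of $g_i$ converge to $g_i$ in $L^1(\sigma_x)$ for every $x$. It follows that the restriction of $g_i$ to $S(x)$ is its Sobolev trace, and so lies in $H^{1/2}(S(x))$. It also follows that an inequality $g_I\ge c$ that holds almost everywhere on an open set holds $\sigma_x$-almost everywhere on that set.

For a bounded Borel function $u$ on $S(x)$ and $0<|z-x|<2$, let $M_xu(z)$ be the mean of $u$ over the circle $S(x)\cap S(z)$. By rotational symmetry,
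\begin{equation}\label{density}
\sigma*(u\sigma_x)\quad\text{has density}\quad \Phi(z-x)\,M_xu(z).
\end{equation}

\begin{definition}
For $x\in\Sigma$, let $K(x)$ be the family of all sets of colors $I$ such that $g_I$ has essential infimum $0$ on every neighborhood of $x$.
\end{definition}

The family $K(x)$ contains $\emptyset$ and is closed under taking subsets.

\begin{prop}\label{palette}
Let $x\in\Sigma$. One can assign to the points $z\in S(x)\cap\Sigma$, in a Borel way, sets of colors $P(z)$ (palettes) such that:

(a) if $i\in P(z)$, then $z\in V_i$ and $g_i(z)=0$;

(b) for each $z$, one has $P(z)\cap P(z')=\emptyset$ for almost all $z'\in\Sigma$ on the circle $S(x)\cap S(z)$;

(c) $P(z)\notin K(x)$ for $\sigma_x$-almost all $z$.
\end{prop}

\begin{proof}
Let $Z_i=\{z\in S(x):g_i(z)=0\}$ and $h_i=M_x\one_{Z_i}$. For $0<|z-x|<2$ put
$$G_i(z)=g_i(z)+h_i(z)+\min\{1,\dist(z,V_i)\},\qquad P(z)=\{i:G_i(z)=0\}.$$
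Properties (a) and (b) are immediate. By~\eqref{density},
$\int_{A_i}\Phi(z-x)h_i(z)\,dz=\int_{Z_i}g_i\,d\sigma_x=0$.
So $G_i$ vanishes at almost every point of $A_i$ in its domain.

Fix $I\in K(x)$. For $n\ge2$ let $x_n$ be a uniform random point of the set $\{x'\in B(x,1/n):g_I(x')<1/n\}$, which has positive measure. Let $\nu_n$ be its density, and let $e$ be an independent random vector with law $\sigma$. We claim that
\begin{equation}\label{conv}
\mathbb E\,|G_i(x_n+e)-G_i(x+e)|\to0.
\end{equation}
In view of~\eqref{shift}, only the term $h_i$ needs proof. We have $1/(12\pi)\le\Phi(w)\le1/(4\pi)$ for $1/2\le|w|\le3/2$. So for $u\ge0$ formula~\eqref{density} gives
$$\mathbb E\,M_xu(x_n+e)\le12\pi\int(\sigma*(u\sigma_x))\,(\sigma*\nu_n)\,dz=12\pi\int u\,(\Phi*\nu_n)\,d\sigma_x\le3\int u\,d\sigma_x .$$
Also $\mathbb E\,M_xu(x+e)=\int u\,d\sigma_x$. Hence we may approximate $\one_{Z_i}$ in $L^1(\sigma_x)$ by a continuous function $u$, with an error uniform in $n$. Then $M_xu$ is continuous, and~\eqref{conv} follows.

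The probability that $x_n+e\in\bigcup_{i\in I}A_i$ equals $\mathbb E\,g_I(x_n)\le1/n$, and the law of $x_n+e$ is absolutely continuous. Therefore, given that $x+e\in\Sigma$, with probability tending to $1$ we have $\min_{i\notin I}G_i(x_n+e)=0$. By~\eqref{conv}, $P(z)\not\subset I$ for almost all $z\in S(x)\cap\Sigma$. This holds for each $I\in K(x)$, which proves (c).
\end{proof}

Call a family of triples a \emph{cycle} if every pair is contained in an even number of its triples.

\begin{prop}\label{acyclic}
For every $x\in\Sigma$, the family $K(x)$ contains no set of four colors and no nonempty cycle of triples.
\end{prop}

\begin{proof}
A family of nonempty sets is \emph{intersecting} if no two of its members are disjoint. The empty family is allowed.

\medskip
\noindent{\bf (i).} {\it There are no intersecting families $\mathcal N_{-1},\mathcal N_0,\mathcal N_1$ with the following two properties: every set of colors not in $K(x)$ contains a member of one of them, and $N\cup N'\notin K(z)$ for all $N\in\mathcal N_{-1}$, $N'\in\mathcal N_1$, $z\in\Sigma$.}

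\medskip
Suppose that they exist. Use longitude $\theta\in\R/2\pi\Z$ and latitude $a$ on $S(x)$, and take a narrow band $|a|\le a_0$ contained in $\Sigma$. By Proposition~\ref{palette}(c), there is a measurable function $c$ on the band, with values $-1,0,1$, such that $P(z)$ contains a member of $\mathcal N_{c(z)}$ for almost all $z$. The points
$$z=(\theta,a),\quad z'=(\theta+\beta(a,b),b),\qquad\text{where}\quad\beta(a,b)=\arccos\frac{1/2-\sin a\sin b}{\cos a\cos b},$$
are at distance $1$. We give the set of these pairs the measure $d\theta\,da\,db$. By Proposition~\ref{palette}(b), $c(z)\ne c(z')$ for almost all pairs. Let $s=\pm1$ be the sign of $c(z')-c(z)$.

We show that $s$ is almost everywhere a function of $z$ alone. This is clear where $c(z)=\pm1$, and it is clear everywhere if $\mathcal N_{-1}$ or $\mathcal N_1$ is empty. Otherwise put $u_\pm=\min\{g_N:N\in\mathcal N_{\pm1}\}$. The second property and the compactness of the band give $u_++u_-\ge c_0>0$ almost everywhere on the band. By Proposition~\ref{palette}(a), the function
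$$u=\max\{-1,\min\{1,(u_--u_+)/c_0\}\}$$
equals $c$ almost everywhere on $\{c\ne0\}$. It is a Lipschitz function of the $g_i$, so it lies in $H^{1/2}$ of the band. For fixed $a$ the map $(\theta,b)\mapsto z'$ is a diffeomorphism of the band. Hence, for almost every $z$, the function $b\mapsto u(z')$ lies in $H^{1/2}(-a_0,a_0)$. For almost every $z$ with $c(z)=0$, this function equals $s=\pm1$ almost everywhere. An integer-valued $H^{1/2}$ function on an interval is constant (see, e.g.,~\cite{B}), which proves the assertion.

In the same way $s$ is a function of $z'$ alone. Thus $s=s_1(\theta,a)=s_2(\theta+\beta(a,b),b)$, and the Fourier coefficients in $\theta$ satisfy
$$\widehat s_1(m,a)=e^{im\beta(a,b)}\,\widehat s_2(m,b)\quad\text{for almost all }a,b.$$
If they were not almost everywhere zero for some $m\ne0$, then $e^{im\beta}$ would be a product of a function of $a$ and a function of $b$. This would force $\partial_a\partial_b\beta\equiv0$, whereas $\partial_a\partial_b\beta(0,0)=2/\sqrt3$. So only $m=0$ remains, and $s$ is constant. This is impossible, because $c(z)$ and $c(z')$ have the same integral.

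\medskip
\noindent{\bf (ii).} {\it No set of four colors belongs to $K(x)$.}

\medskip
If $1234\in K(x)$, apply (i) with $\mathcal N_{-1}=\emptyset$, $\mathcal N_0=\{\{5\}\}$, $\mathcal N_1=\{\{6\}\}$. Since $x$ is arbitrary, the second property in (i) now holds whenever all the unions $N\cup N'$ have at least four elements.

\medskip
\noindent{\bf (iii).} {\it No nonempty cycle is contained in $K(x)$.}

\medskip
Let $Z\subset K(x)$ be a minimal nonempty cycle. Each pair lies in $0$, $2$ or $4$ of its triples. If no pair lies in four, then the link of each vertex is a $2$-regular graph on at most five vertices, that is, a single circuit. So $Z$ is a triangulated closed surface with at most six vertices. These are the four spheres and the projective plane in the table below.

Now let $123,124,125,126\in Z$. For $j=1,2$ the graph $\{ab\subset3456:jab\in Z\}$ has four vertices of odd degree. The two graphs have no common edge, since otherwise $Z$ would properly contain the boundary of a tetrahedron. So both are perfect matchings, say $\{34,56\}$ and $\{35,46\}$. The remaining triples must then be $345,456$ or $346,356$, and the permutation $(34)(56)$ interchanges these options. This gives the last row.

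\begin{center}
\begin{tabular}{l|c|c|c}
$Z$ & $\mathcal N_{-1}$ & $\mathcal N_0$ & $\mathcal N_1$\\ \hline
tetrahedron & $1234$ & $5$ & $6$\\
triangular bipyramid & $123$ & $6$ & $45$\\
octahedron & $12$ & $34$ & $56$\\
$123,124,134,235,245,346,356,456$ & $234,345$ & $15,16$ & $26$\\
six-vertex projective plane & -- & the ten triples not in $Z$ & --\\
$123,124,125,126,134,156,235,246,345,456$ & -- & $135,145,146,234,245,256$ & $36$
\end{tabular}
\end{center}

Each row lists, up to renaming the colors, all minimal sets that are not contained in a triple of $Z$. Every set outside $K(x)$ contains one of them. All the families are intersecting; for the projective plane, recall that it contains exactly one of any two complementary triples. So each row contradicts (i).
\end{proof}

\subsection{Smoothing the coloring}\label{secsmooth}

Fix a smooth probability density $\psi$ supported in the unit ball, and let $\psi_r(x)=r^{-3}\psi(x/r)$. For radii $r_n\to0$, chosen below, put $f_i^n=\one_{A_i}*\psi_{r_n}$. Since $A_i$ contains no two points at distance $1$,
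\begin{equation}\label{sum}
f_i^n(y)+f_i^n(y')\le1\qquad\text{if }|y-y'|=1.
\end{equation}
In what follows $n$ may run through any subsequence. Limits of compact sets are taken in the Hausdorff metric. Recall that a bounded sequence of continua with diameters bounded away from zero has a subsequence converging to a continuum.

\begin{prop}\label{smooth}
There are radii $r_n\to0$ and sets $O_n$, each a finite union of disjoint closed balls with sum of radii at most $2^{-n}$, such that the following holds for every $\eta>0$.

(a) If $x_n\to x\in\Sigma$, $x_n\notin\Int O_n$, and $f_i^n(x_n)\ge\eta$ for all $i\in I$, then $I\in K(x)$.

(b) If continua $Y_n$ converge to a continuum $C\subset\Sigma$ and $f_i^n\ge\eta$ on $Y_n\setminus O_n$, then $C$ has color $i$.
\end{prop}

\begin{proof}
Put $\mathcal E=\sum_i|\nabla g_i|^2\in L^1_{\rm loc}$. Fix $n$. For $r<1$ call a point $x\in B(0,n)$ \emph{bad} if $\int_{B(x,r)}\mathcal E>r/n$. Take a maximal family of disjoint balls of radius $r$ with bad centers. If it has $N$ members and union $X$, then $Nr\le n\int_X\mathcal E$. So $Nr$ is bounded and $X$ has volume $O(r^2)$. The same inequality now shows that $Nr\to0$ as $r\to0$.

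Choose $r_n<1/n$ with $3Nr_n\le2^{-n}$. The concentric closed balls of radius $3r_n$ contain all bad points in their interiors. As long as two balls meet, replace them by one ball that contains both and has radius at most the sum of their radii. The result is $O_n$.

(a) For large $n$ the point $x_n$ lies in $B(0,n)$ and is not bad. Let $m_i$ be the mean of $g_i$ over $B(x_n,r_n)$. By the Poincar\'e inequality, the mean of $|g_i-m_i|^2$ over this ball is $O(r_n^{-1}\int_{B(x_n,r_n)}\mathcal E)=O(1/n)$. For $i\in I$ the set $A_i$, on which $g_i=0$, fills a fraction of the ball bounded away from zero. Hence $m_i\to0$ for all $i\in I$, and $I\in K(x)$.

(b) For large $n$ the connected set $Y_n$ does not lie in one ball of $O_n$. So each of its points is within $2^{1-n}$ of the closure of $Y_n\setminus O_n$, and thus within $2^{1-n}+r_n$ of $V_i$. Therefore $C\subset V_i$.

The set of $y$ for which $S(y)$ meets $O_n$ has volume $O(2^{-n})$. Hence for almost every $y\in A_i$ the sphere $S(y)$ misses $O_n$ for all large $n$, and also $f_i^n(y)\to1$. If such a point $y$ belonged to $U(C)$, then $S(y)$ would meet $Y_n$ for large $n$, contradicting~\eqref{sum}. So $A_i$ has measure zero in the open set $U(C)$, and $U(C)\cap V_i=\emptyset$.
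\end{proof}

Call a horizontal plane in $\Sigma$ \emph{admissible} if it misses $O_n$ for all large $n$. By the Borel--Cantelli lemma, almost every horizontal plane in $\Sigma$ is admissible.

\paragraph{Regions with three colors.}
Let $L\subset W$ be a compact subset of finitely many admissible planes, and suppose that each point of $L$ is at distance $1$ from some point of $W$. For large $n$ the map $f^n=(f_1^n,f_2^n,f_3^n)$ sends $L$ into the triangle $\{p\in\R^3:p_i\ge0,\ \sum p_i=1\}$. Identify the boundary of the triangle with $\R/3\Z$, giving each side length $1$. Let $o_n$ be any points of the triangle tending to its center. Let $F_n$ be the composition of $f^n$ with the projection from $o_n$ to the boundary.

\begin{prop}\label{circle}
(a) If $y,y'\in W$ and $|y-y'|=1$, then $123\notin K(y)$, and no pair of colors from $123$ lies in both $K(y)$ and $K(y')$.

(b) For large $n$ the map $F_n:L\to\R/3\Z$ is well defined and continuous. There are $\delta_n\to0$ such that $\dist(F_n(y),F_n(y'))\ge1-\delta_n$ for all $y,y'\in L$ with $|y-y'|=1$.
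\end{prop}

\begin{proof}
(a) The set $S(y)\cap W$ is nonempty and open in $S(y)$, and the palettes on it are subsets of $123$. So $123\notin K(y)$ by Proposition~\ref{palette}(c).

Suppose that $12\in K(y)$. Then almost all these palettes contain $3$. Hence $S(y)\cap W\subset V_3$, and $g_3=0$ almost everywhere on $S(y)\cap W$. By~\eqref{density}, $A_3$ has measure zero in the open set
$$\{z:\ 0<|z-y|<2,\ \ S(z)\cap S(y)\cap W\ne\emptyset\}.$$
So this set misses $V_3$. It contains all points $z\ne y$ of $S(y')\cap W$ close to $y$. If also $12\in K(y')$, then these points lie in $V_3$, a contradiction.

(b) By (a) and Proposition~\ref{smooth}(a), $\min_{i\le3}f_i^n\to0$ uniformly on $L$. This gives the first assertion. For the second, consider pairs $y_n,y_n'\in L$ at distance $1$ such that $y_n\to y$, $y_n'\to y'$, $f^n(y_n)\to p$ and $f^n(y_n')\to p'$. The points $p,p'$ lie on the boundary, and it suffices to show that their distance along it is at least $1$. By~\eqref{sum}, $p_i+p_i'\le1$.

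If they lie on one side, say $p_3=p_3'=0$, then $p'=(p_2,p_1,0)$. They cannot be interior points of this side, since then $12\in K(y)\cap K(y')$. So they are its two ends. Otherwise they lie on two different sides, which meet, say, at $(1,0,0)$. One arc between them has length $(1-p_1)+(1-p_1')\ge1$, and the other contains the third side.
\end{proof}

We use (b) as follows. Let $y(s),y'(s)$ be paths in $L$ with $|y(s)-y'(s)|\equiv1$, and let $\varphi_1,\varphi_2$ be continuous real lifts of $F_n$ along them. Then, for large $n$, there is a single integer $D$ with
\begin{equation}\label{lift}
\varphi_2(s)-\varphi_1(s)\in3D+[1-\delta_n,\,2+\delta_n]\qquad\text{for all }s.
\end{equation}

\paragraph{Short and long vertices.}
Fix an admissible plane $\Pi$, a circle $\Gamma\subset\Pi$, and a number $0<\tau<\frac12\dist(\Pi,\partial\Sigma)$. The statements below refer to an arbitrary fixed compact part of $\Sigma$ and hold for large $n$. For $t\in\R^6$ with $|t|<1/n$ put
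$$R_i=\{z:\ f_i^n(z)+t_i=\max_j(f_j^n(z)+t_j)\},\qquad R_I=\bigcap_{i\in I}R_i .$$
We omit $n$ from this notation. On $R_i$ we have $f_i^n\ge1/7$. By Propositions~\ref{acyclic} and~\ref{smooth}(a), $R_I\subset\Int O_n$ if $|I|\ge4$.

By Sard's theorem we can choose $t$ so that, for every $I$, the $|I|-1$ equations saying that the $f_i^n+t_i$, $i\in I$, coincide are regular on $\R^3$, on $\Pi$, on $\Gamma$ and on each boundary sphere of $O_n$. Then, for a triple $T$, the set $R_T\setminus\Int O_n$ is a smooth one-dimensional manifold, transversal to $\Pi$, whose ends are its points on these spheres. On $\Pi$ and on each sphere, $R_{ij}$ is a one-dimensional manifold whose ends are exactly the points of the sets $R_T$ with $T\supset ij$.

A \emph{vertex of type $T$} is a point $v\in R_T\cap\Pi$. Let $J(v)$ be the connected component of $R_T\cup O_n$ containing $v$. Call $v$ \emph{short} if $\diam J(v)<\tau$, and \emph{long} otherwise. For a long vertex let $J'(v)$ be the component of $v$ in $J(v)\cap\overline B(v,\tau/3)$.

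\begin{prop}\label{parity}
(a) If $v$ is short, then $J(v)\cap\Pi$ consists of an even number of short vertices of the same type.

(b) If long vertices $v_n$ of type $T$ converge to $x$, then a subsequence of $J'(v_n)$ converges to a continuum that has all colors in $T$. In particular, $x$ is a triple point of type $T$.
\end{prop}

\begin{proof}
(a) For a ball of $O_n$, let $Z$ be the family of triples $T$ such that $R_T$ has an odd number of points on its boundary sphere. Each $R_{ij}$ has an even number of ends on this sphere, so $Z$ is a cycle. Suppose that $Z\ne\emptyset$ for some ball for infinitely many $n$. Along a subsequence $Z$ is the same and the balls converge to a point $x\in\Sigma$. Then $Z\subset K(x)$ by Proposition~\ref{smooth}(a), contrary to Proposition~\ref{acyclic}.

So for large $n$ each ball carries an even number of ends of $R_T\setminus\Int O_n$. The set $J(v)$ consists of finitely many balls, which miss $\Pi$, and of arcs and closed curves of $R_T$. The number of its crossings with $\Pi$ has the same parity as the number of ends on its balls above $\Pi$, and so is even.

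(b) The closed connected set $J(v)$ leaves the ball $\overline B(v,\tau/3)$. By the boundary bumping theorem, $J'(v)$ reaches the boundary of this ball. Now apply Proposition~\ref{smooth}(b).
\end{proof}

\subsection{Proof of Lemma~\ref{L2}}

Let $x,x'$ be triple points of type $456$ at the same height, with $d=|x-x'|\in[1,2)$. Let $\Gamma_1$ be the equator of $S(x)$. Let $\Gamma_2$ be the parallel of $S(x')$ at a small height $h>0$ above $x'$. It has radius $\rho=\sqrt{1-h^2}$, and its unit chords subtend an angle $\alpha$ close to $\pi/3$.

Consider a point of $\Gamma_1$ with polar coordinates $(\ell,\theta)$ about the axis of $\Gamma_2$. It is at distance $1$ from the points of $\Gamma_2$ with longitudes $\theta\pm\gamma$ exactly when
$$\cos\gamma=\frac{\ell^2+\rho^2+h^2-1}{2\ell\rho}.$$
The right side equals $\ell/(2\rho)$, and $\ell$ ranges over $[d-1,d+1]$. So for small $h$ there is an arc of $\Gamma_1$, avoiding the axis, along which the right side passes from a value greater than $1$ to a value less than $\cos\alpha$. This property survives small perturbations of the two horizontal circles. By Proposition~\ref{cont}(b) we may therefore assume that they lie in $W$ and in admissible planes.

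We obtain a path $y(s)\in\Gamma_1$, $0\le s\le1$, at distance $1$ from the points of $\Gamma_2$ with longitudes $\theta(s)\pm\gamma(s)$, where $\gamma(0)=0$ and $\gamma(1)=\alpha$. Take $L=\Gamma_1\cup\Gamma_2$, and let $\varphi:\R\to\R$ be a lift of $F_n$ along $\Gamma_2$. Apply~\eqref{lift} to $y(s)$ and each of the two paths $\theta(s)\pm\gamma(s)$. These paths start at the same point, so the two integers $D$ coincide. Hence, with $\theta=\theta(1)$,
$$|\varphi(\theta+\alpha)-\varphi(\theta-\alpha)|\le1+2\delta_n .$$
On the other hand, \eqref{lift} for a unit chord rotating in $\Gamma_2$ gives
$$\varphi(\theta+\alpha)-\varphi(\theta-\alpha)\in6\Z+[2-2\delta_n,\,4+2\delta_n].$$
These are incompatible when $\delta_n<1/4$. \qed

\subsection{Proof of Lemma~\ref{L3}}

We may assume that $T=456$, $T'=124$ and $\delta<1$. On a sphere from Proposition~\ref{cont}(b) choose two circles $\Gamma,\Gamma'\subset W$ in admissible planes. We take $\Gamma$ close to the equator of $S(x)$, and $\Gamma'$ close to the parallel of $S(x)$ at a small fixed height $h>0$. We can arrange the following.
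\begin{itemize}
\item The closed disc $\Delta$ bounded by $\Gamma$ has radius less than $1$ and lies in $B(x,1+\delta)$.
\item The unit chords of $\Gamma$ subtend an angle $\alpha<2\pi/5$.
\item Points of $\Gamma$ and $\Gamma'$ at distance $1$ differ in longitude by $\alpha'\in(\pi/6,\pi/3)$. Indeed, before the perturbation $\cos\alpha'=1/(2\sqrt{1-h^2})$.
\end{itemize}

Let $\Pi$ be the plane of $\Gamma$. Choose $\tau$ so small that the closed $\tau$-neighborhood $L_0$ of $\Gamma$ in $\Pi$ lies in $W$ and each of its points is at distance $1$ from a point of $\Gamma$. We use both constructions of Section~\ref{secsmooth}, with $L=L_0\cup\Gamma'$. For large $n$ there are no vertices in $L_0$, since $\min_{i\le 3}f^n_i\to0$ there.

As $o_n$ take the point $p$ of the triangle with $p_1+t_1=p_2+t_2=p_3+t_3$. Then $R_{12}\cap L$ is a fiber of $F_n$. After adding a constant to $F_n$, it is $F_n^{-1}(0)$. Parametrize $\Gamma$ by longitude, and let $\varphi:\R\to\R$ be a lift of $F_n$ along $\Gamma$. By~\eqref{lift} there are integers $w,D$, depending on $n$, such that for all $\theta$
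\begin{equation}\label{wind}
\varphi(\theta+2\pi)=\varphi(\theta)+3w,\qquad\varphi(\theta+\alpha)-\varphi(\theta)\in3D+[1-\delta_n,\,2+\delta_n].
\end{equation}
Reversing the orientation replaces $D$ by $-D-1$. So, along a subsequence, we may assume that $D\ge0$. Statements (i)--(iii) hold for large $n$.

\medskip
\noindent{\bf (i).} {\it $w\ge3(D+1)$.}

\medskip
The mean of $\varphi(\theta+\alpha)-\varphi(\theta)$ is $3w\alpha/(2\pi)$. Since $\alpha<2\pi/5$, \eqref{wind} gives $w\ge5D+2$. It remains to exclude $w=2$. Passing from $\Gamma$ to $\Gamma'$ and back, we get from~\eqref{lift} an integer $D'$ such that
$$\varphi(\theta+2\alpha')-\varphi(\theta)\in3D'+[2-2\delta_n,\,4+2\delta_n]\quad\text{for all }\theta.$$
If $w=2$, the left side has mean $6\alpha'/\pi$. This is a fixed number in $(1,2)$, which is impossible for small $\delta_n$.

\medskip
Put $\Lambda=\varphi^{-1}(3\Z)$, and call $\varphi(p)/3$ the \emph{level} of $p\in\Lambda$. By the choice of $t$, the set $\Lambda$ is discrete and $\varphi-\varphi(p)$ changes sign at each $p\in\Lambda$. There is a $\kappa\in(0,\alpha/2)$ such that, for large $n$,
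\begin{equation}\label{gap}
\text{no two points of $\Lambda$ differ by a number in $[\alpha-\kappa,\alpha+\kappa]$.}
\end{equation}
Otherwise Proposition~\ref{smooth}(a) would give points $y,y'\in\Gamma$ at distance $1$ with $12\in K(y)\cap K(y')$, contrary to Proposition~\ref{circle}(a).

Let $Y$ be the union of $R_{12}\cap\Delta$ and the sets $J(v)$ for all short vertices $v\in R_{12}\cap\Delta$. Since $L_0$ contains no vertices, $Y\cap\Pi=R_{12}\cap\Delta$. For $p,q\in\Lambda$ write $p\sim q$ if $|p-q|\le\pi$ and $\Gamma(p),\Gamma(q)$ lie in the same component of $Y$.

\medskip
\noindent{\bf (ii).} {\it If $p\sim q$ and $p\le q$, then $q-p<\alpha$, and $\Lambda$ misses both intervals $[p,q]\pm\alpha$.}

\medskip
For $q-p\le\kappa$ this follows from~\eqref{gap}. Suppose that there are counterexamples with $q-p>\kappa$ for infinitely many $n$. Pass to a subsequence along which the points involved converge on $\Gamma$ and the components converge to a continuum $C$. It has color $1$ by Proposition~\ref{smooth}(b). So $\diam C\le1$, and~\eqref{gap} gives $q-p<\alpha-\kappa$ for large $n$.

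Suppose that $m\in\Lambda\cap([p,q]+\alpha)$. By~\eqref{gap}, $\alpha+\kappa<m-p<2\alpha<\pi$ and $0<m-q<\alpha-\kappa$. So the limit of $\Gamma(m)$ lies in $U(C)$. It also lies in $V_1$, because $f_1^n(\Gamma(m))\ge1/7$. This is a contradiction. The interval $[p,q]-\alpha$ is symmetric.

\medskip
By (ii), $\sim$ is an equivalence relation, and each class maps bijectively onto the intersection of $\Gamma$ with a component of $Y$. All points of a class have the same level. Indeed, $\varphi(p+\alpha)$ and $\varphi(q+\alpha)$ lie between the same two consecutive multiples of $3$, so $\varphi(p)=\varphi(q)$ by~\eqref{wind}.

Call a class, and its points, \emph{live} if the corresponding component contains a long vertex. A class that is not live has even size. Indeed, the arcs of $R_{12}\cap\Delta$ in its component have an even number of ends. The ends that are not on $\Gamma$ are the vertices of the component, and their number is even by Proposition~\ref{parity}(a).

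\medskip
\noindent{\bf (iii).} {\it There are three live points that cut $\Gamma$ into arcs of angles greater than $\alpha+\kappa$.}

\medskip
Since $w>0$, the number of points of each level $j$ is finite and odd. So some of them are live; let $p_j$ be the largest live one. Then $p_{j+w}=p_j+2\pi$.

Let $j'\ge j+D+1$. By~\eqref{wind}, $\varphi(p_j+\alpha)<3j'$. So an odd number of points of level $j'$ lie to the right of $p_j+\alpha$. By (ii), no class has points on both sides of $p_j+\alpha$. Hence one of these points is live, and $p_{j'}>p_j+\alpha+\kappa$ by~\eqref{gap}. In view of (i), the points $p_0$, $p_{D+1}$, $p_{2D+2}$ are as required.

\medskip
For $l=1,2,3$ take the component of $Y$ through the $l$-th of these points, choose a long vertex $v_l$ in it, and adjoin $J'(v_l)$. Along a subsequence, the resulting sets converge to continua $C_l$ of color $1$, and the $v_l$ converge to triple points $x_l\in C_l\cap\Delta$ of types $\{1,2,a_l\}$.

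By (iii), any two of the $C_l$ contain points at distance greater than $1$. By Proposition~\ref{cont}(a), the pairwise distances between the $x_l$ are at least $1$. They are less than $2$, because the $x_l$ lie in $\Delta$. So $a_1,a_2,a_3$ are distinct by Lemma~\ref{L2}. None of them is $3$, by Lemma~\ref{L1} applied to $x$ and $x_l$. Hence one of them is $4$. \qed

\subsection{Proof of Theorem~\ref{meas}}\label{secmeas}

Take an admissible plane $\Pi$ and a point $o\in\Pi$. Let $Q\subset\Pi$ be the closed disc of radius $20$, and $\Gamma\subset\Pi$ the circle of radius $10$, both centered at $o$. Define short and long vertices as in Section~\ref{secsmooth}.

A \emph{cell of color $i$} is a component of the union of $R_i\cap Q$ and the sets $J(v)$ for all short vertices $v\in R_i\cap Q$. Each vertex in $Q$ lies in exactly three cells, one for each color of its type. By Propositions~\ref{smooth}(b) and~\ref{cont}(a), all cells have diameter less than $3/2$ for large $n$. Call a triple of cells \emph{odd} if they have an odd number of common vertices in $Q$. The following statements hold for large $n$.

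\medskip
\noindent{\bf (i).} {\it If two long vertices in $Q$ lie in one cell, then their types do not have exactly two common colors.}

\medskip
Otherwise adjoin the two sets $J'(v)$ to the cell and pass to the limit. We get a continuum that has the color of the cell and contains continua $C,C'$ with triples of colors $T,T'$, where $|T\cap T'|=2$. All distances between $C$ and $C'$ are at most $1$. By~\eqref{three}, there are $x\in C$ and $x'\in C'$ with $|x-x'|<1$. The complement of $T$ has exactly one color in common with $T'$. So Lemma~\ref{L3}, applied at $x'$, gives a triple point of this complementary type at distance less than $2$ from $x$. This contradicts Lemma~\ref{L1}.

\medskip
\noindent{\bf (ii).} {\it On the long vertices of a given type in $Q$, the relation $|v-v'|<3/2$ is transitive.}

\medskip
The set of all subsequential limits, as $n\to\infty$, of distances between such vertices is closed. It misses $[1,2)$ by Proposition~\ref{parity}(b) and Lemma~\ref{L2}. So there is a $\kappa\in(0,1/2)$ such that, for large $n$, none of these distances lies in $[1-\kappa,2-\kappa]$. A distance less than $3/2$ is then less than $1-\kappa$. The sum of two such distances is less than $2-\kappa$, and (ii) follows.

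\medskip
Divide $\Pi$ into three closed sectors of angle $2\pi/3$ with apex $o$, numbered $0,1,2$. Label each cell with the number of some sector that it meets. Call a triple of cells, and any common vertex of them, \emph{rainbow} if the three labels differ. A rainbow vertex is within $3/2$ of each sector, and hence within distance $2$ of $o$.

\medskip
\noindent{\bf (iii).} {\it The number of odd rainbow triples is odd.}

\medskip
This is the counting argument of Sperner's lemma. Consider those arcs of the sets $R_{ij}\cap\Pi$ inside $\Gamma$ whose two cells are labeled $0$ and $1$. An odd number of them end at a vertex exactly when the vertex is rainbow. Their ends on $\Gamma$ are the points where the label changes between $0$ and $1$. All these points lie in the arc of angle $\pi/3$ centered on the common ray of sectors $0$ and $1$. The label $2$ does not occur on this arc, and its two ends have labels $0$ and $1$. So the number of ends on $\Gamma$ is odd. Hence the number of rainbow vertices is odd, which gives (iii).

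\medskip
\noindent{\bf (iv).} {\it The number of odd rainbow triples is even.}

\medskip
Call a cell \emph{inner} if it lies in $B(o,10)$. By Proposition~\ref{parity}(a), three inner cells have an even number of common short vertices. So an odd triple of inner cells has a common long vertex. Two inner cells of different colors $i,j$ meet in $\Pi$ along whole arcs and closed curves of $R_{ij}$, so they have an even number of common vertices. Hence they belong to an even number of odd triples.

Join two odd triples if they share two cells. Let $\mathcal Z$ be a component of the resulting graph that contains a rainbow triple, and let $v_0$ be a long common vertex of that triple. We claim that each triple in $\mathcal Z$ has a long common vertex $v$, of the same type as $v_0$, with $|v-v_0|<3/2$. Suppose that this holds for some triple. The cells of an adjacent triple are then inner, so they have a long common vertex $v'$. The vertices $v$ and $v'$ lie in two common cells. Their types coincide by (i), and $|v'-v_0|<3/2$ by (ii). This proves the claim.

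Thus all cells occurring in $\mathcal Z$ are inner, and each pair of cells lies in an even number of triples of $\mathcal Z$. A triple contains an odd number of pairs labeled $0,1$ exactly when it is rainbow. So $\mathcal Z$ contains an even number of rainbow triples, which proves (iv).

\medskip
Statements (iii) and (iv) contradict each other. \qed

\subsection{Proof of Theorem~\ref{transfer}}

Step (i) follows the planar argument of~\cite{OAI}; see also~\cite{KKV}. The treatment of the third coordinate in~\cite{KKV} uses vertical translations, which do not preserve a layer. Step (ii) replaces it by a compactness argument.

Let $H$ be the set of algebraic numbers in $(0,\eps)$. Put $\rho(h)=\sqrt{1-h^2}$, and let $\lambda_\rho$ be the uniform probability measure on the circle of radius $\rho$ about $0\in\R^2$.

\medskip
\noindent{\bf (i).} {\it There are measurable functions $q_{i,t}\ge0$ on $\R^2$, for $1\le i\le m$ and $t\in H$, such that almost everywhere
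$$\sum_iq_{i,t}=1,\qquad q_{i,t}\cdot(\lambda_{\rho(s-t)}*q_{i,s})=0\qquad(s,t\in H).$$}

Let $\Omega$ be the nonempty compact metrizable space of proper $m$-colorings of the countable set $E\times H$. The solvable group $E\rtimes E_1$ acts on it by horizontal motions, so there is an invariant Borel probability measure $\mu$. Let $\mathsf T_a$, $a\in E$, be the translation operators on $L^2(\mu)$.

Let $\mathcal H$ be the set of $v\in L^2(\mu)$ for which $a\mapsto\mathsf T_av$ is continuous in the Euclidean topology. It is a closed invariant subspace containing the constants. It is closed under conjugation and under taking the positive part of a real function. The orthogonal projection $\mathsf P$ onto $\mathcal H$ therefore commutes with the group and fixes $1$. It also preserves nonnegativity: if $v\ge0$, then the positive part of $\mathsf Pv$ is at least as close to $v$ as $\mathsf Pv$ is.

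Let $v\perp\mathcal H$ be fixed by $E_1$. Its spectral measure on $\widehat E$ is $E_1$-invariant. This measure vanishes on $\mathcal C$, because the range of the spectral projection of $\mathcal C$ lies in $\mathcal H$ by dominated convergence. By Theorem~\ref{rigid} it is a multiple of the Haar measure, so $\langle\mathsf T_av,v\rangle=0$ for $a\ne0$. By polarization, $\langle\mathsf T_av,v'\rangle=0$ for $a\neq0$ and any two such vectors $v,v'$.

Let $b_{i,t}$ be the indicator of the event that the point $(0,t)$ has color $i$, and put $p_{i,t}=\mathsf Pb_{i,t}$. Then $p_{i,t}\ge0$ and $\sum_ip_{i,t}=1$. The difference $b_{i,t}-p_{i,t}$ is orthogonal to $\mathcal H$ and fixed by $E_1$. Since all colorings in $\Omega$ are proper,
$$\langle\mathsf T_ap_{i,s},p_{i,t}\rangle=\langle\mathsf T_ab_{i,s},b_{i,t}\rangle=0\qquad\text{if }a\in E,\ |a|=\rho(s-t).$$
On $\mathcal H$ the representation $\mathsf T$ extends continuously to $\R^2$. The radius $\rho(s-t)$ is positive and algebraic, so the points $a$ above are dense in the circle, and the left side vanishes on the whole circle. Choose jointly measurable versions of the functions $(a,\omega)\mapsto(\mathsf T_ap_{i,t})(\omega)$. Since $H$ is countable, Fubini's theorem shows that for almost every $\omega$ they satisfy (i) as functions of $a$.

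\medskip
\noindent{\bf (ii).} {\it There are measurable functions $q_i\ge0$, vanishing outside $\Sigma$, such that $\sum_iq_i=1$ and $q_i\cdot(\sigma*q_i)=0$ almost everywhere on $\Sigma$.}

\medskip
Choose step functions $t\mapsto t_N\in H$ on $(0,\eps)$ with $|t_N-t|\le1/N$. Put $q_i^N(a,t)=q_{i,t_N}(a)$. Along a subsequence these functions converge weak-$*$ in $L^\infty(\Sigma)$ to functions $q_i\ge0$ with sum $1$.

Let $X$ be a bounded open subset of $\Sigma$ and $u^N=q_i^N\one_X$. The height of a uniform point of the unit sphere is uniform on $[-1,1]$. Hence
$$\langle\sigma*u^N,u^N\rangle=\frac12\int_0^\eps\!\!\int_0^\eps\big\langle\lambda_{\rho(s-t)}*u^N(\cdot,s),\,u^N(\cdot,t)\big\rangle\,ds\,dt .$$
By (i), the integrand becomes zero if $\rho(s-t)$ is replaced by $\rho(s_N-t_N)$. Convolution with $\lambda_\rho$ on $L^2(\R^2)$ has the Bessel multiplier $J_0(\rho|\xi|)$. As $J_0$ is continuous and vanishes at infinity, this operator is uniformly continuous in norm as a function of $\rho\in[\rho(\eps),1]$. So $\langle\sigma*u^N,u^N\rangle\to0$.

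Convolution with $\sigma$ maps $L^2(X)$ boundedly into $H^1(\R^3)$, and so compactly into $L^2(X)$. We may therefore pass to the weak limit and obtain $\langle\sigma*(q_i\one_X),q_i\one_X\rangle=0$. Since $X$ is arbitrary, (ii) follows.

\medskip
The last step is the usual density argument, which goes back to~\cite{F}. Let $B_i\subset\Sigma$ be the set where $i$ is the first index with $q_i>0$, and let $A_i$ be the set of density points of $B_i$. The $A_i$ are disjoint Borel subsets of $\Sigma$ and cover almost all of it. Suppose that $x,y\in A_i$ and $|x-y|=1$. Then $B_i\cap(B_i-e)$ has positive measure for all unit vectors $e$ close to $y-x$. This contradicts (ii). \qed

\subsection{Proof of Theorem~\ref{main}}

For the lower bound we may assume that $\eps<1$. A proper $6$-coloring of $\R^2\times[0,\eps]$ would give a measurable $6$-coloring of $\Sigma$ by Theorem~\ref{transfer}, contrary to Theorem~\ref{meas}. For $k\ge1$ the layer $\R^2\times[0,\eps]^k$ contains a copy of $\R^2\times[0,\eps]$, and the matching upper bound is in Theorem~\ref{old}. \qed

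\section{Conclusion and questions for further research}

For each $k\ge1$, the function $\eps\mapsto\chi(\R^2\times[0,\eps]^k)$ equals $7$ on $(0,\sqrt{3/(7k)})$. Our argument does not determine its value at $\eps=0$. The third dimension is used both for the $H^1$ regularity of spherical means and to extend triple points to continua. By Theorem~\ref{main}, the inequality $\chi(\R^n\times[0,\eps])>\chi(\R^n)$ suggested in~\cite{KVC} holds for $n=2$ and all $\eps>0$ if and only if $\chi(\R^2)=6$.

By the de~Bruijn--Erd\H{o}s theorem, every layer $\R^2\times[0,\eps]$ contains a finite unit distance graph of chromatic number $7$. The proof gives no bound on its size.

\begin{question}
How many vertices does such a graph need, as a function of $\eps$?
\end{question}

\begin{question}
What is the supremum of the $\eps$ for which $\chi(\R^2\times[0,\eps])=7$?
\end{question}

\begin{question}
Does the bound $10$ of~\cite{CKSV} already hold for $\R^3\times[0,\eps]$ with arbitrarily small $\eps$?
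\end{question}

\end{document}
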